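\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\title[A Morse--Sard theorem for power nonlinearities]
{A Morse--Sard theorem for the Yamabe, Hardy--Sobolev and Lane--Emden equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the energies of solutions to $-\Delta u=|u|^{4/(d-2)}u$ in $\dot H^1(\R^d)$, and to its Hardy--Sobolev version, with no assumption of sign, symmetry or nondegeneracy. For $d\ge5$ the nonlinearity has only finite smoothness, and it has been open whether these energies can fill an interval. We prove that they cannot: their finite sums form a closed set of Hausdorff dimension zero, which contains every Palais--Smale level. The main step is a Morse--Sard theorem for arbitrary superlinear powers on compact manifolds. It also shows that the superlinear Lane--Emden spectrum of a smooth bounded domain has dimension zero.
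\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and background}
We consider the critical elliptic equation
\begin{equation}\label{eq}
-\Delta u=|x|^{-\gamma}|u|^{p-1}u,\quad x\in\R^d,\qquad p=\frac{d+2-2\gamma}{d-2},
\end{equation}
where $d\ge3$, $0\le\gamma<2$, and $u\in\dot H^1(\R^d)$ is real- or complex-valued. This is the \emph{Yamabe equation} if $\gamma=0$ and the \emph{Hardy--Sobolev equation} if $\gamma>0$. Its solutions are the critical points of the energy
\[
E_\gamma(u):=\frac12\int_{\R^d}|\nabla u|^2\,dx-\frac1{p+1}\int_{\R^d}\frac{|u|^{p+1}}{|x|^\gamma}\,dx .
\]
For $\gamma=0$ they are the bubbles in Struwe's compactness theorem \cite{Str} and the solitons of the energy-critical wave and heat equations (see \cite{DJKM,Ary}). Thus the critical values of $E_\gamma$ govern the amounts of energy that can concentrate in these problems.

The question of this paper is how large the set of critical values can be. Let $\gamma=0$ for the moment. Positive solutions are unique up to symmetries \cite{CGS}, and Weth \cite{Wet} proved that the energies of sign-changing solutions stay above twice the ground state energy by a fixed amount. On the other hand, Ding \cite{Din} and del Pino, Musso, Pacard and Pistoia \cite{dMPP} constructed solutions of arbitrarily large energy, and no classification is available. For $d=3,4$ the energy is a polynomial, and a \L ojasiewicz--Simon argument shows that it has countably many critical values. Aryan \cite{Ary} uses this fact to prove bubbling along arbitrary time sequences for the heat flow in these two dimensions, and treats $d\ge5$ by another method. To our knowledge, for $d\ge5$ it has not been excluded that every sufficiently large number is a critical value.

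The obstacle is the limited smoothness of $|u|^{p+1}$ at $u=0$. The abstract results require either analyticity (Fu\v c\'\i k, Ne\v cas, Sou\v cek and Sou\v cek \cite{FNSS}) or a number of derivatives that grows with the dimension of the kernel of the Hessian (Pohozaev \cite{Poh}). Whitney's example \cite{Whi} shows that some such hypothesis is needed for general functionals. A restriction of the same kind appears in the recent theorem of Fern\'andez Bonder, Pinasco and Salort \cite{FPS} on the measure of the spectrum of the $p$-Laplacian for $p$ near $2$. For \eqref{eq} with $\gamma=0$ and $d\ge5$, the function $|u|^{p+1}$ has fewer than four derivatives, while neither the kernel of the Hessian nor the singularities of the nodal set are under control.

\subsection{Statement of the results}
Let $\cE_\gamma$ be the set of energies of nonzero solutions to \eqref{eq}, and put
\[
\cE_\gamma^*:=\{c_1+\dots+c_J\ ;\ J\ge0,\ c_1,\dots,c_J\in\cE_\gamma\}.
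\]
A number $c$ is a \emph{Palais--Smale level} if there are $\phi_n\in\dot H^1(\R^d)$ with $E_\gamma(\phi_n)\to c$ and $E_\gamma'(\phi_n)\to0$ in $\dot H^{-1}(\R^d)$.

\begin{thm}\label{main}
Let $d\ge3$ and $0\le\gamma<2$.
\begin{itemize}
\item[(i)] The set $\cE_\gamma^*$ has Hausdorff dimension zero.
\item[(ii)] The set $\cE_\gamma^*$ is closed and contains every Palais--Smale level.
\end{itemize}
In particular, the critical values of $E_\gamma$ form a nowhere dense set of measure zero.
\end{thm}

We derive (i) from a theorem on compact manifolds, in which the exponent is arbitrary. Let $M$ be a compact smooth Riemannian manifold of dimension $d\ge2$, with or without boundary. Let $b\in C^\infty(M;\R)$, and suppose that $L:=-\Delta_M+b$ is positive definite on $H^1_0(M)$. Let $w:=\varrho^{-\gamma/2}$ with $0\le\gamma<2$, where $\varrho\ge0$ is a smooth function that has finitely many zeros and, near each of them, is comparable to the squared distance from it. For $p>1$ and $\lambda\in\R$, the problem and its energy are
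\begin{equation}\label{eqM}
Lu=w\,(|u|^{p-1}u+\lambda u),\qquad u\in H^1_0(M;\mathbb C),
\end{equation}
\[
I(u):=\frac12\int_M(|\nabla u|^2+b|u|^2)\,dx-\int_M\Big(\frac{|u|^{p+1}}{p+1}+\frac\lambda2|u|^2\Big)w\,dx .
\]
A bounded subset of $\R$ has \emph{box dimension zero} if, for every $\eta>0$ and all small $\delta>0$, it is covered by at most $\delta^{-\eta}$ intervals of length $\delta$.

\begin{thm}\label{sard}
For every $R>0$, the set
\[
\{I(u)\ ;\ u\text{ solves \eqref{eqM}},\ \|u\|_{L^\infty}\le R\}
\]
has box dimension zero.
\end{thm}

\begin{rem}
By Theorem \ref{main}, the energy is constant on every connected set of solutions to \eqref{eq}. Moreover, every interval contains a subinterval on whose preimage under $E_\gamma$ the norm $\|E_\gamma'\|_{\dot H^{-1}}$ has a positive lower bound. Together with \cite[Theorem 1.1]{Ary}, the theorem also confines the final energies of the real $\dot H^1$-bounded global solutions of the energy-critical heat equation to the closed null set $\cE_0^*$.
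\end{rem}

\begin{rem}
We do not prove that $\cE_\gamma$ is countable or discrete. When $\gamma=0$ and $d=3,4$, the statement (i) already follows from the countability mentioned above.
\end{rem}

\subsection{Outline of the proof and contributions}
A finite-dimensional reduction in the manner of Amann and Zehnder \cite{AZ} places the solutions in Theorem \ref{sard} in a family $u_a$, $a\in[0,1]^\ell$. Their energies are then critical values of a function of $a$, whose smoothness is far too low for Sard's theorem.

\medskip\noindent{\bf Approximation in place of smoothness.}
Yomdin \cite{Y83,Y05,YC} showed that the size of a set of critical values is controlled by the rate of approximation by semialgebraic functions (see also \cite{LRT}). We follow this principle. We call a function \emph{tame} if it can be approximated within any power of $\e$ by polynomials on $\e^{-o(1)}$ semialgebraic pieces. Such pieces can follow a moving nodal set, however singular it is. Section \ref{sec:prelim} shows that tame functions are stable under real powers, under integration, and under the Green operator.

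\medskip\noindent{\bf Solving the equation within the class.}
Our main contribution is Lemma \ref{key}, which says that $u_a(x)$ is tame jointly in $x$ and $a$. Tameness survives only a bounded number of operations, whereas an ordinary contraction needs about $\log(1/\e)$ steps. We therefore arrange every iteration to gain a power of $\e$ at each step. For this we split the Green kernel at a distance $\e^\sigma$, and we linearize in $a$ on cubes of side $\e^\sigma$. Each splitting costs a factor $\e^{-O(\sigma)}$ in the number of pieces, and $\sigma>0$ is arbitrary.

\medskip\noindent{\bf Loss of compactness.}
Theorem \ref{main} (i) follows from Theorem \ref{sard} by stereographic projection. For (ii) we use G\'erard's profile decomposition \cite{Ger}. When $\gamma>0$, profiles that move away from the origin do not feel the nonlinearity, as in the work of Chikami, Ikeda and Taniguchi \cite{CIT} on the parabolic equation.

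\subsection{The Dirichlet problem and Yamabe-type equations}
Theorem \ref{sard} applies to two further problems. The first is the Lane--Emden eigenvalue problem
\begin{equation}\label{LE}
-\Delta u=\lambda|u|^{q-2}u,\qquad u\in H_0^1(\Omega),\quad\|u\|_{L^q}=1,
\end{equation}
in a bounded domain. For subcritical $q>2$ its spectrum is closed and unbounded, and its structure is among the open questions discussed by Brasco and Franzina \cite{BF}. The second is the critical equation on a compact manifold, which includes the Brezis--Nirenberg problem. Both are treated in Section \ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}
Throughout, $\chi$ is a smooth radial function on a Euclidean space, with values in $[0,1]$, equal to $1$ for $|z|\le1/2$ and to $0$ for $|z|\ge1$. We identify $\mathbb C$ with $\R^2$.

\subsection{Semialgebraic sets}
A subset of $\R^m$ has \emph{complexity at most $D$} if it is a Boolean combination of at most $D$ sets $\{P>0\}$, where the polynomials $P$ have degree at most $D$. There is no restriction on the coefficients. The complexity of a function is that of its graph. The boundary of such a set lies in the zero set of a nonzero polynomial of degree at most $D^2$. By the Tarski--Seidenberg theorem, a set defined by a first-order formula of bounded length from sets of bounded complexity has bounded complexity. We use this without further mention.

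\begin{lem}\label{sa}
There are constants $C=C(m,D)$ and $c_m$, the latter independent of $D$, such that the following hold for sets of complexity at most $D$ in $\R^m$.
\begin{itemize}
\item[(i)] Given $N$ such sets, there is a partition of $\R^m$ into at most $CN^{c_m}$ sets of complexity at most $C$ such that each given set is a union of members of the partition.
\item[(ii)] If such a set is a compact subset of $[0,1]^m$, it has at most $C$ connected components. Any two points of a component are joined in it by a curve of length at most $C$.
\item[(iii)] The points of $[0,1]^m$ within distance $\rho$ of the boundary of such a set have measure at most $C\rho$.
\item[(iv)] If a polynomial $P$ of degree at most $D$ has a coefficient of modulus $1$, then $\{x\in[0,1]^m;|P(x)|\le t\}$ has measure at most $Ct^{1/D}$.
\end{itemize}
\end{lem}

For (i) see \cite{CEGS} or \cite[Theorem 2.5]{Bas}, for (ii) see \cite[Chapter 4]{YC}, and for (iii) see \cite{Won}. The statement (iv) is the Remez inequality of \cite{BG}.

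\subsection{Tame functions}
A function on $[0,1]^m$ is \emph{of type $(D,N)$} if the cube can be partitioned into at most $N$ sets of complexity at most $D$, on each of which the function is a polynomial of degree at most $D$.

\begin{definition}
For each small $\e>0$, let $\mathcal G_\e$ be a set of bounded Borel functions on $[0,1]^m$. This family is \emph{moderate} if there is $C$ such that $\sup|g|\le\e^{-C}$ for all small $\e$ and all $g\in\mathcal G_\e$. It is \emph{tame} if it is moderate and, for all $A,\eta>0$, there is $D$ with the following property: for all small $\e$ and all $g\in\mathcal G_\e$, there is $\tilde g$ of type $(D,\e^{-\eta})$ such that
\[
\|g-\tilde g\|_{L^1}\le\e^A .
\]
\end{definition}

When $g$ depends on $\e$ and on other parameters, ``$g$ is tame'' refers to the family of all these functions, so the statement is uniform in the parameters. Numbers called \emph{fixed} are independent of $\e$, and no uniformity in them is claimed. Vector- and matrix-valued functions are treated componentwise. We may always assume $\sup|\tilde g|\le2\sup|g|$, since replacing $\tilde g$ by $0$ where it exceeds this bound does not increase the error.

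\begin{lem}\label{glue}
\begin{itemize}
\item[(i)] The sum and the product of two tame functions are tame.
\item[(ii)] Let $g$ be moderate. Suppose that, for all fixed $A,\sigma>0$, there is a tame family such that $g$ is within $\e^A$ in $L^1$ of a sum of at most $\e^{-\sigma}$ of its members. Then $g$ is tame.
\end{itemize}
\end{lem}

\begin{proof}
For (i), intersect the two partitions. For (ii), approximate each summand within $\e^{A+\sigma}$ by a function of type $(D,\e^{-\sigma})$. At most $\e^{-2\sigma}$ pieces occur in total. By Lemma \ref{sa} (i), the sum of the approximations is of type $(C,C\e^{-2c_m\sigma})$, and it is within $2\e^A$ of $g$. Since $c_m$ does not depend on $D$, this proves (ii).
\end{proof}

\begin{lem}\label{comp}
\begin{itemize}
\item[(i)] Let $C_0>0$ be fixed. Let $\Lambda$ be a product of compact intervals in the variables $(t,z)\in\R^k\times\R^{k'}$, on which $|t|\le C_0$ and $|z|\le\e^{-C_0}$. Either variable may be absent. Let $\Phi\in C^\infty(\Lambda)$ satisfy
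\begin{equation}\label{symbol}
|\partial_t^\alpha\partial_z^\beta\Phi|\le C_{\alpha\beta}\,\e^{-C_0}(|z|+\e^{C_0})^{-|\beta|}\quad\text{for all }\alpha,\beta,
\end{equation}
with fixed $C_{\alpha\beta}$. If $\psi$ and $g$ are tame and $g\in\Lambda$ wherever $\psi\ne0$, then $\psi\,\Phi(g)$ is tame. In particular, fixed smooth functions are tame.
\item[(ii)] Let $\Phi$ be a fixed H\"older continuous function of compact support, smooth for $z\ne0$, with $|z|^{|\beta|}|\partial^\beta\Phi|\le C_\beta$ for all $\beta$. If $g$ is tame, then so is $\Phi(g)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Fix $A,\sigma>0$ and put $\tau=\e^\sigma$. Partition the set where $|t|_\infty\le2C_0$ and $|z|_\infty\le2\e^{-C_0}$ into $O(\tau^{-k-k'}\log(1/\e))$ boxes $\omega$, whose sides are comparable to $\tau$ in $t$ and to $\tau(|z|+\e^{C_0})$ in $z$. Fix an integer $j$. If the doubled box $2\omega$ meets $\Lambda$, let $P_\omega$ be the Taylor polynomial of $\Phi$ of degree $j$ at a point of $2\omega\cap\Lambda$. Otherwise put $P_\omega=0$. By \eqref{symbol},
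\[
|\Phi-P_\omega|\le C\e^{-C_0}\tau^j\ \text{ on }2\omega\cap\Lambda,\qquad|P_\omega|+|\nabla P_\omega|\le C\e^{-2C_0}\ \text{ on }2\omega .
\]
Fix $A'>C_0+\sigma$, and choose $\tilde g$ of type $(D,\e^{-\sigma})$ such that $|g-\tilde g|\le\e^{A'}$ outside a set of measure $\e^{A'}$. Put
\[
\tilde\Phi:=\sum_\omega\one_\omega(\tilde g)P_\omega(\tilde g).
\]
At a point outside the exceptional set where $\psi\ne0$, we have $\tilde g\in\omega$ and $g\in2\omega\cap\Lambda$ for some $\omega$. Hence $\|\psi(\Phi(g)-\tilde\Phi)\|_{L^1}\le\e^A$ if $j$ and $A'$ are large. The function $\tilde\Phi$ is moderate and of type $(D',\e^{-(k+k'+2)\sigma})$ with $D'$ fixed. Multiplying it by an approximation of $\psi$ gives (i).

(ii) For fixed $B>0$, the statement (i) applies to $\Phi(0)+(1-\chi(z/\e^B))(\Phi(z)-\Phi(0))$. This function is uniformly within $\e^A$ of $\Phi$ if $B$ is large.
\end{proof}

\subsection{Integration}
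The next lemma is in the spirit of the preparation theorem of Lion and Rolin \cite{LR}. We give a direct proof.

\begin{lem}\label{root}
A moderate family of functions of bounded complexity is tame.
\end{lem}

\begin{proof}
After a moderate affine change, the values lie in $[0,1]$. A graph has empty interior, so it lies in the zero set of a nonzero polynomial $P(x,y)$ of bounded degree. It therefore suffices to prove the following, by induction on the degree of $P$ in $y$: if $S\subset[0,1]^m$, if $\xi:S\to[0,1]$ has bounded complexity, and if $P(x,\xi(x))=0$ on $S$, then $\xi\one_S$ is tame.

If $\partial_yP\equiv0$, then $S$ is a null set. Otherwise, normalize $P$ so that the largest coefficient of $\partial_yP$ has modulus $1$, and write $q_x:=\partial_yP(x,\cdot)$. Fix $A,\sigma>0$ and put $\tau=\e^\sigma$. By Lemma \ref{sa} (iv), after removing from $S$ a set of bounded complexity and of measure at most $\e^A$, we may assume that $q_x$ has a coefficient of modulus at least $\e^C$ for every $x\in S$.

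Consider the finite set consisting of $0$, $1$, the zeros of $q_x$ in $[0,1]$ and, unless $q_x$ is constant, the zeros of $q_x'$ in $[0,1]$. Let $\theta(x)$ be its point nearest to $\xi(x)$, the smaller one in case of a tie. The function $\theta$ has bounded complexity, and $S$ splits into four parts on which $\theta$ is $0$, $1$, a root of $\partial_yP$, or a root of $\partial_y^2P\not\equiv0$. Hence $\theta\one_S$ is tame by induction. Choose $\tilde\theta$ of type $(D,\e^{-\sigma})$ such that
\begin{equation}\label{theta}
|\tilde\theta-\theta|\le\tau\e^A
\end{equation}
on $S$, outside a set of measure $\e^A$. Put $\rho:=|\xi-\theta|$. On $\{\rho\le\e^A\}$ we approximate $\xi$ by $\tilde\theta$.

Now let $\rho>\e^A$. On $(\xi-\rho,\xi+\rho)$ the polynomial $q_x$ is monotone and has no zero. Thus $|q_x|\le|q_x(\xi)|$ on one half of this interval. The equivalence of norms on polynomials of bounded degree gives
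\begin{equation}\label{markov}
|q_x^{(i)}(\xi)|\le C\rho^{-i}|q_x(\xi)|\quad\text{for all }i.
\end{equation}
In particular, $\e^{C}\le|q_x(\xi)|\le C$ with a new fixed $C$. Round $\xi-\theta$ and $q_x(\xi)$ toward zero to numbers $s_1$ and $s_2$ of the form $\pm(1+\tau)^i$, $i\in\mathbb Z$. This splits $\{\rho>\e^A\}$ into $O(\tau^{-2}\log^2(1/\e))$ sets of bounded complexity, on which $s_1$ and $s_2$ are constant. The map
\[
H_x(y):=y-P(x,y)/s_2
\]
fixes $\xi(x)$, and \eqref{markov} gives $|H_x'(y)|\le C\tau$ for $|y-\xi|\le2\tau\rho$. Wherever \eqref{theta} holds, the point $\tilde\theta+s_1$ lies in this interval. Hence its $j$-th iterate under $H_x$ is within $(C\tau)^j\le\e^A$ of $\xi$, for a fixed large $j$. This iterate is a polynomial in $x$ of bounded degree on each of at most $\e^{-4\sigma}$ pieces of bounded complexity. Finally, we replace the approximation by $0$ outside $S$ and wherever it leaves $[-1,2]$. The total error in $L^1$ is $O(\e^A)$.
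\end{proof}

\begin{lem}\label{int}
If $g$ is tame on $[0,1]^{m+1}$, then $\int_0^1g(\cdot,y)\,dy$ is tame on $[0,1]^m$.
\end{lem}

\begin{proof}
Fix $A,\sigma>0$. Approximate $g$ within $\e^A$ by a moderate function $\sum_jP_j\one_{S_j}$ of type $(D,\e^{-\sigma})$. Each fiber of $S_j$ is a union of a bounded number of intervals. Thus $\int_0^1P_j\one_{S_j}\,dy$ is an alternating sum of values of a primitive of $P_j$ at the endpoints of these intervals, and so it has bounded complexity. These integrals form a tame family by Lemma \ref{root}, and Lemma \ref{glue} (ii) applies.
\end{proof}

\subsection{The Green operator}\label{sub:green}
Embed $M$ smoothly in a Euclidean space, so that $|x-y|$ is defined for $x,y\in M$. Take a smooth triangulation of $M$, and cut each simplex into $d+1$ parts according to which barycentric coordinate is largest. This gives finitely many smooth embeddings $[0,1]^d\to M$ whose images cover $M$ and overlap in null sets. A function on $M^j\times[0,1]^\ell$ is called tame if all its pullbacks by these embeddings are tame. Since the Jacobians are smooth, Lemmas \ref{glue} and \ref{comp} carry over, and integration over a factor $M$ preserves tameness.

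Let $G$ be the Dirichlet Green function of $L$. It is symmetric and smooth off the diagonal. Fix $s\in(\gamma,2)$. The usual pointwise bound and rescaled elliptic estimates give
\begin{equation}\label{Gbound}
|\nabla_x^jG(x,y)|\le C_j|x-y|^{s-d-j},\qquad j\ge0 .
\end{equation}
For $0<h<1$ we define
\begin{gather*}
\cK f(x):=\int_MG(x,y)w(y)f(y)\,dy,\\
\cN_hf(x):=\int_M\chi\Big(\frac{x-y}h\Big)G(x,y)w(y)f(y)\,dy,\qquad\cS_h:=\cK-\cN_h .
\end{gather*}
From now on, $\|\cdot\|$ denotes the supremum norm and the associated operator norm.

\begin{lem}\label{green}
Put $\kappa:=s-\gamma>0$.
\begin{itemize}
\item[(i)] $\|\cN_h\|\le Ch^\kappa$, and $\|\nabla^j\cS_hf\|\le C_jh^{-j}\|f\|$ for all $j\ge0$.
\item[(ii)] $\cK$ is a norm limit of operators whose kernels are finite sums of products $e(x)e'(y)$ with $e,e'\in C^\infty(M)$.
\item[(iii)] Let $h=\e^\sigma$ with $\sigma>0$ fixed. Then $\cK$, $\cN_h$ and $\cS_h$, acting in $x$, preserve tameness on $M\times[0,1]^\ell$.
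\end{itemize}
\end{lem}

\begin{proof}
For a zero $y_0$ of $\varrho$, we have $|x-y|^{s-d}|y-y_0|^{-\gamma}\le|x-y|^{\kappa-d}+|y-y_0|^{\kappa-d}$. Hence the integral of $|x-y|^{s-d}w(y)$ in $y$ over any ball of radius $h$ is at most $Ch^\kappa$. With \eqref{Gbound}, this proves (i). It also shows that the operator with the smooth kernel
\begin{equation}\label{kernel}
\Big(1-\chi\Big(\frac{x-y}\delta\Big)\Big)G(x,y)\cdot\Big(1-\chi\Big(\frac{\varrho(y)}{\delta^2}\Big)\Big)w(y)
\end{equation}
is within $C\delta^\kappa$ of $\cK$. The Stone--Weierstrass theorem now gives (ii).

Let $\delta=\e^B$ with $B$ fixed. The first factor in \eqref{kernel} is tame by Proposition \ref{Gtame} in the appendix. The second factor and $\chi((x-y)/h)$ are tame by Lemma \ref{comp} (i). Operators with tame kernels preserve tameness by Lemma \ref{int}. Since $B$ is arbitrary, (iii) follows.
\end{proof}

\section{Proof of Theorem \ref{sard}}

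\subsection{Reduction to the key lemma}
Fix $R>0$ and set
\[
W(z):=\chi\Big(\frac z{4R}\Big)\Big(\frac{|z|^{p+1}}{p+1}+\frac\lambda2|z|^2\Big),\qquad F:=\nabla W,\qquad\mu:=\sup|F'|.
\]
The derivative $F'$ is H\"older continuous with exponent $\vartheta:=\min\{1,p-1\}$, and Lemma \ref{comp} (ii) applies to both $F$ and $F'$. Every solution with $\|u\|\le R$ satisfies $u=\cK F(u)$.

By Lemma \ref{green} (ii), we can fix a finite-rank operator $\cK_0$ with smooth kernel such that
\[
\cT:=\cK-\cK_0\quad\text{satisfies}\quad\mu\|\cT\|\le\tfrac14 .
\]
All functions $\cK_0F(u)$ lie in a bounded subset of the range of $\cK_0$. Choose an affine map $a\mapsto e_a$ from a cube $Q=[0,1]^\ell$ into this range, whose image contains that subset. By the contraction principle, the equation
\begin{equation}\label{ua}
u_a=e_a+\cT F(u_a)
\end{equation}
has a unique bounded solution, and $a\mapsto u_a$ is of class $C^1$ in the supremum norm. Put
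\[
r_a:=u_a-\cK F(u_a)=e_a-\cK_0F(u_a),\qquad\varphi(a):=\int_M|r_a|^2\,dx .
\]
By uniqueness, every solution with $\|u\|\le R$ equals $u_a$ for some zero $a$ of $\varphi$.

To compute its energy we use the dual form of the functional (cf.\ \cite{CE}):
\[
f(a):=\int_M\Big(u_a\cdot F(u_a)-W(u_a)-\frac12F(u_a)\cdot\cK F(u_a)\Big)w\,dx .
\]
If $u_a$ is a solution with $\|u_a\|\le R$, testing \eqref{eqM} with $u_a$ gives $f(a)=I(u_a)$. The symmetry of $G$ gives
\[
\partial_{a_i}f=\int_Mr_a\cdot F'(u_a)\,\partial_{a_i}u_a\;w\,dx .
\]
Since $r_a$ lies in a fixed finite-dimensional space, it follows that
\begin{equation}\label{grad}
|\nabla f|\le C\varphi^{1/2}\quad\text{on }Q .
\end{equation}
We have to show that $f(\{\varphi=0\})$ has box dimension zero. The key is the following.

\begin{lem}\label{key}
The function $(x,a)\mapsto u_a(x)$ is tame on $M\times Q$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{sard}, given Lemma \ref{key}]
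The function $\varphi$ is tame by Lemmas \ref{key}, \ref{comp} and \ref{int}. Let $C_1$ be its Lipschitz constant. Fix $\eta\in(0,1)$ and put $\rho:=\e^{\ell+2}$. There is $\tilde\varphi=\sum_jP_j\one_{S_j}$ of type $(D,\e^{-\eta})$ with $\|\varphi-\tilde\varphi\|_{L^1}\le\e^2\rho^\ell$. Hence
\[
Z:=\{|\varphi-\tilde\varphi|>\e\}\quad\text{has measure at most }\e\rho^\ell .
\]
Define
\[
S_j':=S_j\cap\{|P_j|\le(C_1+1)\e\},\qquad S_j'':=\{a\ ;\ \operatorname{dist}(a,\R^\ell\setminus S_j')\ge\rho\}.
\]
The sets $S_j''$ are compact and have bounded complexity.

If $a\in S_j''$ and $\e$ is small, the open ball of radius $\rho$ about $a$ lies in $S_j'$ and contains a point outside $Z$. Thus $\varphi\le C\e$ on $S_j''$. By \eqref{grad} and Lemma \ref{sa} (ii), the set $f(S_j'')$ is covered by $C$ intervals of length $C\e^{1/2}$.

Next, let $\varphi(a)=0$. The points of $Q$ within distance $\e$ of $a$ have measure at least $c\e^\ell$, and those outside $Z$ belong to $\bigcup_jS_j'$. By Lemma \ref{sa} (iii), the sets $S_j'\setminus S_j''$ have total measure at most $C\e^{-\eta}\rho=o(\e^\ell)$. Therefore $a$ is within distance $\e$ of some $S_j''$.

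Since $f$ is Lipschitz, $f(\{\varphi=0\})$ is covered by $C\e^{-\eta}$ intervals of length $C\e^{1/2}$ for all small $\e$. As $\eta$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Proof of the key lemma}
We need two lemmas. In the first, $a$ is only a parameter, so nothing is asserted about the way the approximations depend on it.

\begin{lem}\label{single}
The functions $u_a$, $a\in Q$, form a tame family on $M$.
\end{lem}

\begin{lem}\label{resolvent}
Let $V$ be a tame $2\times2$ matrix function on $M$ with $|V|\le\mu$. If $g$ is tame on $M\times Q$, then so is $(1-\cT V)^{-1}g$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{key}]
Fix $A,\sigma>0$, and divide $Q$ into cubes $Q'$ of side $\delta$ comparable to $\e^\sigma$. Let $a'$ be the center of $Q'$, and put $V:=F'(u_{a'})$. Define functions on $M\times Q$ by
\[
v_0:=u_{a'},\qquad v_{j+1}:=(1-\cT V)^{-1}\big(e_a+\cT(F(v_j)-Vv_j)\big).
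\]
By Lemmas \ref{single} and \ref{comp} (ii), $v_0$ and $V$ are tame, uniformly in $Q'$. By Lemmas \ref{green} and \ref{resolvent}, so is $v_j$ for every fixed $j$.

The equation \eqref{ua} gives
\[
v_{j+1}-u_a=(1-\cT V)^{-1}\cT\big(F(v_j)-F(u_a)-V(v_j-u_a)\big).
\]
For $a\in Q'$ we have $\|u_a-u_{a'}\|\le C_2\delta$. As long as $\|v_j-u_a\|\le C_2\delta$, the H\"older continuity of $F'$ yields
\[
\|v_{j+1}-u_a\|\le C\delta^\vartheta\|v_j-u_a\|.
\]
By induction, $|v_j-u_a|\le C_2\delta(C\delta^\vartheta)^j=o(\e^A)$ on $M\times Q'$ for a fixed large $j$. Hence $u_a(x)$ is within $\e^A$ of $\sum_{Q'}\one_{Q'}v_j$, a sum of $O(\e^{-\ell\sigma})$ members of a tame family. Lemma \ref{glue} (ii) completes the proof.
\end{proof}

In the two remaining proofs we fix $A,\sigma>0$, put $h=\e^\sigma$, and write
\[
\cT=\cN+\cS,\qquad\cN:=\cN_h,\qquad\cS:=\cS_h-\cK_0 .
\]
The statements (i) and (iii) of Lemma \ref{green} hold for $\cN$ and $\cS$. By \emph{cells of size $r$} we mean the pieces of $M$ obtained by dividing each of the cubes of Subsection \ref{sub:green} into congruent cubes of side comparable to $r$.

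\begin{proof}[Proof of Lemma \ref{single}]
We have $u_a=\psi+\cN F(u_a)$, where $\psi:=e_a+\cS F(u_a)$ satisfies
\[
\|\nabla^j\psi\|\le C_jh^{-j}\quad\text{for all }j,
\]
uniformly in $a$. For each cell $\omega$ of size $h$, the function $\psi\one_\omega$ is tame, uniformly in $\omega$ and $a$. This is Lemma \ref{comp} (i), with $t$ the rescaled coordinate on $\omega$.

Fix an integer $k$, and let $\omega^*$ be the union of the cells at distance at most $kh$ from $\omega$. Their number is bounded independently of $h$. Hence the iterates
\[
U^\omega_0:=0,\qquad U^\omega_{j+1}:=\psi\one_{\omega^*}+\cN F(U^\omega_j),\qquad 0\le j<k,
\]
are tame. Let $U_j$ be defined in the same way with $\psi$ in place of $\psi\one_{\omega^*}$. The kernel of $\cN$ is supported in $\{|x-y|\le h\}$, so $U_k^\omega=U_k$ on $\omega$. Moreover,
\[
\|u_a-U_k\|\le(\mu\|\cN\|)^k\|u_a\|\le C(Ch^\kappa)^k=o(\e^A)
\]
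if $k$ is large. Thus $u_a$ is within $\e^A$ of $\sum_\omega\one_\omega U_k^\omega$, which has $O(\e^{-d\sigma})$ terms. We conclude by Lemma \ref{glue} (ii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{resolvent}]
Fix an integer $k$. We use cells of size $h^2$, and write $\langle\cdot,\cdot\rangle$ for the $L^2$ product with respect to Lebesgue measure in the cube coordinates. Let $\Pi$ be the orthogonal projection onto the $\R^2$-valued functions that are polynomials of degree less than $k$ on each cell. By scaling, $\|\Pi\|\le C_k$. Taylor's formula and Lemma \ref{green} (i) therefore give
\[
\|\cS-\Pi\cS\|\le C_k(h^2)^kh^{-k}=C_kh^k .
\]
Since $g$ is moderate and $\|\cT V\|\le1/4$, we can choose $k$ so large that $(1-\cT V)^{-1}g$ is within $\e^A$ of
\[
v:=(1-\cN V-\Pi\cS V)^{-1}g .
\]

Put $\cX:=(1-\cN V)^{-1}$ and $\cY:=\Pi\cS V\cX$. The operator $\cX$ preserves tameness: since $\|\cN V\|\le C\e^{\kappa\sigma}$, a fixed partial sum of its Neumann series approximates it within any prescribed power of $\e$. As $\e\to0$, we have $\Pi\cS\to\cT$ and $\cX\to1$ in norm, so $\|\cY\|\le1/2$ for small $\e$. The factorization $1-\cN V-\Pi\cS V=(1-\cY)(1-\cN V)$ gives
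\[
v=\cX g+\cX(1-\cY)^{-1}\cY g .
\]

Choose an orthonormal basis $\{\phi_i\}$ of the range of $\Pi$, each member of which is supported in one cell. It is a tame family with $O(h^{-2d})$ members. The operator $(1-\cY)^{-1}$ maps the range of $\Pi$ into itself. Hence
\[
v(x,a)=(\cX g)(x,a)+\sum_{i,j}b_{ij}\,c_j(a)\,(\cX\phi_i)(x),
\]
where
\[
b_{ij}:=\langle(1-\cY)^{-1}\phi_j,\phi_i\rangle,\qquad c_j(a):=\langle\cS V\cX g(\cdot,a),\phi_j\rangle .
\]
The constants $b_{ij}$ are moderate, and the functions $c_j$ are tame by Lemmas \ref{green} and \ref{int}. So $v$ is a sum of $O(\e^{-4d\sigma})$ members of a tame family, and Lemma \ref{glue} (ii) applies.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Proof of the dimension part (i)}\label{sub:dim}
Let $\xi\in\mathbb S^d$ correspond to $x\in\R^d$ under stereographic projection, and write
\[
u(x)=\Big(\frac2{1+|x|^2}\Big)^{\frac{d-2}2}v(\xi).
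\]
This identifies $\dot H^1(\R^d)$ with $H^1(\mathbb S^d)$. It transforms \eqref{eq} into \eqref{eqM}, and $E_\gamma$ into $I$, with
\[
M=\mathbb S^d,\quad b=\frac{d(d-2)}4,\quad\lambda=0,\quad\varrho=\Big(\frac{2|x|}{1+|x|^2}\Big)^2=1-\xi_{d+1}^2 .
\]
The Hardy--Sobolev inequality becomes $\|\phi\|_{L^{p+1}(w)}\le C\|\phi\|_{H^1}$.

Every solution $v$ is bounded, by the argument of Brezis and Kato \cite{BK}. Indeed, suppose that $v\in L^{2\beta+2}(w)$ for some $\beta\ge0$, and put $\phi:=v\min\{|v|,k\}^\beta$. Testing the equation with $v\min\{|v|,k\}^{2\beta}$ gives, for any $N>0$,
\[
\|\phi\|_{H^1}^2\le C_\beta N^{p-1}\int|v|^{2\beta+2}w+C_\beta\|v\one_{\{|v|>N\}}\|_{L^{p+1}(w)}^{p-1}\|\phi\|_{L^{p+1}(w)}^2 .
\]
The last term is absorbed for large $N$. Letting $k\to\infty$, we get $v\in L^{(\beta+1)(p+1)}(w)$. By iteration, $v\in L^q(w)\subset L^q$ for every finite $q$. Since $\gamma<2$, it follows that $w|v|^p\in L^r$ for some $r>d/2$, and hence $v\in L^\infty$.

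Let $\cE(R)$ be the set of energies of the solutions with $\|v\|_{L^\infty}\le R$. By Theorem \ref{sard}, it is covered by $\delta^{-\eta}$ intervals of length $\delta$, for any $\eta>0$ and small $\delta$. The sums of $J$ of its elements are then covered by $\delta^{-J\eta}$ intervals of length $J\delta$. Taking the union over $J,R\in\mathbb N$, we see that $\cE_\gamma^*$ is a countable union of sets of box dimension zero. This proves (i). \qed

\subsection{Proof of the closedness part (ii)}
For $\gamma=0$ this part is a form of Struwe's theorem \cite{Str}. We give a proof for all $\gamma$, starting from the following decomposition.

\begin{prop}[\cite{Ger}]\label{profile}
Let $\{\phi_n\}$ be bounded in $\dot H^1(\R^d)$. Along a subsequence, there are $\psi^j\in\dot H^1(\R^d)$, possibly zero, and operators
\[
g_n^j\psi:=(\lambda_n^j)^{-\frac{d-2}2}\psi\big((\cdot-x_n^j)/\lambda_n^j\big),\qquad j\ge1,
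\]
with the following properties. If $r_n^J:=\phi_n-\sum_{j\le J}g_n^j\psi^j$, then, as $n\to\infty$,
\begin{gather*}
(g_n^j)^{-1}\phi_n\rightharpoonup\psi^j,\qquad(g_n^j)^{-1}r_n^J\rightharpoonup0\quad(j\le J),\\
\|\phi_n\|_{\dot H^1}^2=\sum_{j\le J}\|\psi^j\|_{\dot H^1}^2+\|r_n^J\|_{\dot H^1}^2+o(1).
\end{gather*}
Moreover, $\lim_{J\to\infty}\limsup_{n\to\infty}\|r_n^J\|_{L^{2d/(d-2)}}=0$.
\end{prop}

Let $\{\phi_n\}$ be a Palais--Smale sequence at the level $c$. The identity
\begin{equation}\label{nehari}
E_\gamma(\phi)-\frac1{p+1}E_\gamma'(\phi)\phi=\Big(\frac12-\frac1{p+1}\Big)\|\phi\|_{\dot H^1}^2
\end{equation}
shows that it is bounded. Apply Proposition \ref{profile}. We may assume that, for each $j$, the points $y_n^j:=x_n^j/\lambda_n^j$ converge or tend to infinity. The function $(g_n^j)^{-1}\phi_n$ solves \eqref{eq} with the weight $|x+y_n^j|^{-\gamma}$, up to an error that tends to zero in $\dot H^{-1}$. We pass to the limit against test functions, using Rellich's theorem. If $\gamma=0$ or $y_n^j$ converges, a translate of $\psi^j$ solves \eqref{eq}. Otherwise $\psi^j$ is harmonic, and hence zero.

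By the Hardy--Sobolev inequality, the norms of nonzero solutions have a positive lower bound. So $\psi^j=0$ for all $j$ larger than some $J$, and $r_n:=r_n^J$ tends to zero in $L^{2d/(d-2)}$. The inequalities of H\"older and Hardy give
\[
\int\frac{|r_n|^{p+1}}{|x|^\gamma}\,dx\le\Big(\int\frac{|r_n|^2}{|x|^2}\,dx\Big)^{\frac\gamma2}\Big(\int|r_n|^{\frac{2d}{d-2}}\,dx\Big)^{1-\frac\gamma2}\to0 .
\]
Therefore
\[
\|r_n\|_{\dot H^1}^2=\operatorname{Re}(\phi_n,r_n)_{\dot H^1}+o(1)=E_\gamma'(\phi_n)r_n+o(1)\to0 .
\]
Now \eqref{nehari} shows that $c$ is the sum of the energies of the solutions found above. Thus $c\in\cE_\gamma^*$.

Finally, let $c_n\in\cE_\gamma^*$ converge to $c$. Since $\inf\cE_\gamma>0$, we may assume that every $c_n$ is a sum of the same number of elements of $\cE_\gamma$, and that each summand converges. The limit of each summand is a Palais--Smale level, so it belongs to $\cE_\gamma^*$. Hence $c\in\cE_\gamma^*$. \qed

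\section{The Dirichlet problem and Yamabe-type equations}\label{sec:appl}

\subsection{The Dirichlet problem}
Let $\operatorname{Spec}(\Omega;q)$ be the set of $\lambda$ for which \eqref{LE} has a solution.

\begin{thm}
Let $\Omega\subset\R^d$, $d\ge2$, be a smooth bounded domain, and let $2<q<\infty$ with $(d-2)q<2d$. Then every bounded part of $\operatorname{Spec}(\Omega;q)$ has box dimension zero. In particular, the spectrum is nowhere dense and has measure zero.
\end{thm}

\begin{proof}
If $u$ solves \eqref{LE}, then $\lambda^{1/(q-2)}u$ solves \eqref{eqM} on $\overline\Omega$ with $p=q-1$, $w=1$ and no linear terms. Its energy is $(\frac12-\frac1q)\lambda^{q/(q-2)}$, and its supremum is bounded in terms of an upper bound for $\lambda$ (see \cite[Section 2]{BF}). The eigenvalues have a positive lower bound, and $\lambda\mapsto\lambda^{q/(q-2)}$ is bi-Lipschitz on compact subsets of $(0,\infty)$. The assertion follows from Theorem \ref{sard}.
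\end{proof}

\subsection{Yamabe-type equations}
In the critical case no bound on the supremum is available, and the conclusion concerns the Hausdorff dimension.

\begin{thm}
Let $M$ be a compact smooth Riemannian manifold of dimension $d\ge3$, with or without boundary, and let $b\in C^\infty(M;\R)$ be arbitrary. Then the energies of the solutions $u\in H_0^1(M)$ to
\[
-\Delta_Mu+bu=|u|^{\frac4{d-2}}u
\]
form a set of Hausdorff dimension zero.
\end{thm}

\begin{proof}
Adding $\lambda u$ to both sides, with $\lambda$ large, gives a problem of the form \eqref{eqM} with $w=1$ and the same energy. Every solution is bounded, as in Subsection \ref{sub:dim}. Apply Theorem \ref{sard} with $R=1,2,\dots$.
\end{proof}

\appendix

\section{Tameness of the Green function}
On the sphere with the conformal Laplacian, $G$ is a multiple of $|x-y|^{2-d}$, and the following proposition is immediate from Lemma \ref{comp} (i). Only that case is needed for Theorem \ref{main}.

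\begin{prop}\label{Gtame}
For fixed $B>0$, the function $G^B(x,y):=(1-\chi((x-y)/\e^B))G(x,y)$ is tame on $M\times M$.
\end{prop}

The point is that moving $x$ and $y$ together does not worsen the singularity.

\begin{lem}\label{move}
Let $\Theta_t$ be a smooth family of diffeomorphisms of $M$, with $t$ in a compact box. Then $G_t(x,y):=G(\Theta_tx,\Theta_ty)$ satisfies
\[
|\partial_t^\alpha\nabla_x^jG_t(x,y)|\le C_{\alpha j}|x-y|^{-d-j}\quad\text{for all }\alpha,j.
\]
\end{lem}

\begin{proof}
Let $L_t$ be the pullback of $L$ by $\Theta_t$, and let $J_t$ be the Jacobian of $\Theta_t$. Then
\[
\int_MG_t(x,y)f(x)\,dx=\big(L_t^{-1}(f/J_t)\big)(y).
\]
Fix $q>d$. The operators $L_t:W^{2,q}\cap W_0^{1,q}\to L^q$ form a smooth family of isomorphisms, and $W^{2,q}\subset C(M)$. Differentiate the identity in $t$, for $f$ supported away from $y$. By duality, $v_\alpha:=\partial_t^\alpha G_t(\cdot,y)$ is bounded in $L^{q'}(M\setminus\{y\})$, uniformly in $t$ and $y$. Away from $y$, these functions vanish on $\partial M$ and satisfy
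\[
L_tv_\alpha=-\sum_{\beta<\alpha}\binom\alpha\beta(\partial_t^{\alpha-\beta}L_t)v_\beta .
\]
Rescale the ball of radius $r=c|x-y|$ about $x$ to unit size, with $c$ small. The local interior and boundary estimates in $W^{k,q'}$ (see \cite[Chapter 9]{GT}), applied inductively in $|\alpha|$, give
\[
r^j|\nabla^jv_\alpha(x)|\le Cr^{-d/q'}\sum_{\beta\le\alpha}\|v_\beta\|_{L^{q'}}\le Cr^{-d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Gtame}]
Outside a fixed neighborhood of the diagonal, $G^B$ is a fixed smooth function for small $\e$. By a partition of unity, it suffices to treat $\psi G^B$, where $\psi$ is smooth and supported in $U\times U$ for a small neighborhood $U$ of a point $o\in M$. We identify points near $o$ with their coordinates in a chart onto $\R^d$ or onto $\{x_d\ge0\}$, chosen so that $U\subset\{|x|_\infty\le1\}$. The coordinate functions on $U$ are extended smoothly to $M$. The families $\Theta_t$ below are compositions of flows of the vector fields $\partial_i$ or $x_d\partial_d$, cut off outside a large compact part of the chart.

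If $o$ is an interior point, take $\Theta_t(x)=x+t$ for $|t|_\infty\le1$ and $|x|_\infty\le2$, and put
\[
o':=0,\qquad t:=y,\qquad z:=x-y .
\]
If $o\in\partial M$, write $x=(x',x_d)$, and take $\Theta_t(x)=(x'+t',t_dx_d)$ for $t\in[-1,1]^{d-1}\times[\frac12,2]$ and $|x|_\infty\le2$. Choose a smooth $\chi_1$, supported in $[\frac12,2]$, such that $\sum_\nu\chi_1(y_d/\nu)=1$ for $0<y_d\le1$, where $\nu$ runs over $1,\frac12,\frac14,\dots$. For fixed $A'$, the terms with $\nu<\e^{A'}$ contribute $O(\e^{A'-dB})$ to $\psi G^B$ in $L^1$, and there are $O(\log(1/\e))$ other terms. By Lemma \ref{glue} (ii), we may therefore replace $\psi$ by the tame function $\psi\chi_1(y_d/\nu)$ with $\nu\ge\e^{A'}$. We then put
\[
o':=(0,\nu),\qquad t:=(y',y_d/\nu),\qquad z:=\big(x'-y',(x_d-y_d)/t_d\big).
\]
Here $1/t_d$ is understood as a fixed smooth function of $t_d$ with compact support that equals $1/t_d$ on $[\frac12,2]$.

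In both cases $t$ and $z$ are tame functions of $(x,y)$. Wherever $\psi\ne0$, we have
\[
G(x,y)=G_t(o'+z,o'),
\]
the point $o'+z$ lies in $[-2,2]^d$ or in $[-2,2]^{d-1}\times[0,2]$ respectively, and $|z|$ is comparable to $|x-y|$. By Lemma \ref{move}, the function
\[
\Phi(t,z):=\big(1-\chi(z/\e^{B+1})\big)G_t(o'+z,o')
\]
satisfies \eqref{symbol} on the corresponding box, uniformly in $\nu$. For small $\e$,
\[
\psi G^B=\psi\,\big(1-\chi((x-y)/\e^B)\big)\Phi(t,z),
\]
and this is tame by Lemma \ref{comp} (i).
\end{proof}

\end{document}
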